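\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\wsat}{\mathrm{wsat}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}

\title{Uncomputable weak saturation limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\textbf{Abstract.} By a theorem of Alon, the weak saturation number of every graph $F$ satisfies $\wsat(n,F)=w_Fn+o(n)$ for a constant $w_F$. We show that $w_F$ need not be a computable real number: the Turing degrees of these constants are exactly the computably enumerable degrees. We also find a connected graph for which the term $o(n)$ eventually exceeds $\varepsilon(n)n$ for every computable sequence $\varepsilon(n)$ decreasing to zero. Thus Alon's theorem has no effective error term. The main step is an exact reduction from local optimisation problems on finite sets with permutations to weak saturation. Its lower bound comes from an auxiliary hypergraph and a semi-invariant that charges every irregular step of a saturation process. We combine this reduction with the undecidability theorem behind the refutation of the Aldous--Lyons conjecture.

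\section{Introduction}

Let $F$ be a graph with at least one edge. Start with a graph $G$ on $n$ vertices and repeatedly add a missing edge that completes a copy of $F$. If $K_n$ can be reached in this way, then $G$ is \emph{weakly $F$-saturated}. The least number of edges in such a graph is denoted by $\wsat(n,F)$. One often requires $G$ to be $F$-free as well. This does not change the minimum, since an edge of a copy of $F$ can be deleted and then restored.

The study of $\wsat(n,F)$ goes back to Bollob\'as~\cite{Bol}. Exact answers are known for cliques~\cite{Alon,Frankl,Kalai,Lovasz} and for many complete bipartite graphs~\cite{AVZ,Kalai,KMM}. For arbitrary $F$, Alon~\cite{Alon} proved the existence of the \emph{weak saturation limit}
\[
 w_F=\lim_{n\to\infty}\frac{\wsat(n,F)}{n}.
\]
If $F$ has minimum degree $\delta\geq1$, then $\frac{\delta}{2}-\frac{1}{\delta+1}\leq w_F\leq\delta-1$. These bounds were stated by Faudree, Gould, and Jacobson~\cite{FGJ}. Terekhov and Zhukovskii~\cite{TZ} gave a correct proof of the lower one and asked which values in this interval occur. Ascoli and He~\cite{AH} determined all the rational values, which include every rational number at least $3/2$. They also showed that $w_F$ is rational whenever $w_F<\delta/2$, and raised the problem of proving that extremal processes are always periodic.

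Less is known about the rate of convergence. Tuza~\cite{Tuza} conjectured that $\wsat(n,F)=w_Fn+O(1)$, and this holds when $w_F<\delta/2$~\cite{AH}. Shapira and Tyomkyn~\cite{ST} extended Alon's theorem to hypergraphs, and Terekhov~\cite{Ter} shortened their proof. None of these existence proofs gives a rate. On the algorithmic side, the known hardness results~\cite{CX,TT} concern weak saturation in a finite host graph given as input.

In this paper we ask whether $w_F$ can be computed at all, and whether Alon's theorem admits any explicit error term. Both answers are negative. Recall that a real number is \emph{computable} if an algorithm approximates it to any requested precision, and that a set of integers is \emph{computably enumerable} (c.e.) if an algorithm lists its elements.

\begin{theorem}\label{th:degrees}
For every c.e.\ set $H$, there is a connected graph $F$ such that $w_F$ is Turing equivalent to $H$. Conversely, every weak saturation limit is Turing equivalent to a c.e.\ set. In particular, $w_F$ is not computable for some connected graph $F$.
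\end{theorem}

\begin{theorem}\label{th:rate}
There is a connected graph $F$ with the following property. For every computable non-increasing sequence of rationals $\varepsilon(n)\to0$ and all sufficiently large $n$,
\[
 \wsat(n,F)\geq w_Fn+\varepsilon(n)n.
\]
\end{theorem}

An uncomputable number is transcendental, so no periodic construction attains the limit in Theorem~\ref{th:degrees}. Theorem~\ref{th:rate} shows that Tuza's conjecture stays false when $O(1)$ is replaced by $n/\log^* n$, or by $n$ divided by the inverse Ackermann function, even along a subsequence.

We derive both results from a general transfer theorem. A \emph{scheme} $\cS=(S,A,r,f)$ consists of a finite set $S$ of labels, a finite set $A$ of colours, an integer $r\geq2$, and a scoring rule $f$. A \emph{model} is a non-empty finite set $\Omega$ with a colouring $\Omega\to A$ and one permutation of $\Omega$ for each $s\in S$. Words in $S\cup S^{-1}$ act on $\Omega$. The rule assigns to each point $x$ of each model an integer $f(x)$. This integer may depend only on the colours of the points $wx$ and on which of these points coincide, where $w$ ranges over the words of length at most $r$. Set
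\[
 \val(\cS)=\sup_{\Omega}\frac1{|\Omega|}\sum_{x\in\Omega}f(x).
\]
Schemes are a coloured variant of the subgroup tests of Bowen, Chapman, Lubotzky, and Vidick~\cite{BCLV}.

\begin{theorem}\label{th:transfer}
For every scheme $\cS$, there are a connected graph $F$ and integers $K$ and $m\geq1$ such that
\[
 w_F=\frac{K-\val(\cS)}{m}.
\]
\end{theorem}

\paragraph{The method: cells and a semi-invariant.} The lower bound in Theorem~\ref{th:transfer} is presented in the style of Akhmejanova, Vorobyev, and Zhukovskii~\cite{AVZ}. They follow a saturation process by an auxiliary hypergraph, find a linear combination of its parameters that grows at every step, and then study the steps at which it grows by more than the minimum. Their hyperedges split as edges are erased from the complement. Ours are copies of a fixed gadget, called cells, which merge into one large hyperedge. We show that a process with small total excess arranges its cells into a model of $\cS$, and that each defect in this model costs more edges than it can save. Charging edges when their ends first appear in a copy of $F$ is an idea from~\cite{TZ}. Graphs made of gadgets attached to a large clique are used in~\cite{AH,TZ}.

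It then remains to find a scheme with an uncomputable value. Undecidability for local rules on sparse graphs is often obtained from tilings, as in~\cite{Csoka}. Informally, tilings do not suffice here: a large grid can be cut into bounded pieces by few extra edges, and these edges can fake the outcome of any long computation. We use instead the theorem of~\cite{BCLV,BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNVWY} and tolerates a positive density of errors. It gives a separate test for each Turing machine. We place all these tests in a single scheme, on the levels of a hierarchy of geometrically decreasing density. Such hierarchies go back to Robinson~\cite{Rob}, and Hochman and Meyerovitch~\cite{HM} used them to prescribe entropies of subshifts.

\paragraph{Organisation.} Section~\ref{sc:pre} introduces the graph $F$, the auxiliary hypergraph, and the semi-invariant. Theorem~\ref{th:transfer} is proved in Section~\ref{sc:transfer}. In Section~\ref{sc:scheme} we encode a c.e.\ set in the value of a scheme, and in Section~\ref{sc:main} we deduce Theorems~\ref{th:degrees} and~\ref{th:rate}. Section~\ref{sc:further} contains open questions.

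\section{The graph $F$ and auxiliary hypergraphs}\label{sc:pre}

Throughout Sections~\ref{sc:pre} and~\ref{sc:transfer}, the scheme $\cS=(S,A,r,f)$ is fixed. We write $e(\cdot)$ for the number of edges of a graph.

\subsection{The graph $F$}

Let $\cD=S\cup S^{-1}\cup\{1\}$, viewed as a set of formal symbols, and let $d=|\cD|$. The symbol $1$ acts as the identity in every model. The \emph{cone} of a point $x$ is the following rooted digraph. Its vertices are the pairs $(wx,i)$ with $0\leq i\leq r$ and $w\in\cD^i$, and its root is $(x,0)$. The vertex $(y,i)$ has the colour of $y$. For $i<r$ and $s\in\cD$, an arc labelled $s$ goes from $(y,i)$ to $(sy,i+1)$.

Up to isomorphism there are finitely many cones, and the cone $\cC$ of $x$ determines $f(x)$. Let $f_{\max}$ be the largest score that occurs. The \emph{price} of $\cC$ is $\kappa(\cC)=f_{\max}-f(x)$. Let $\kappa_0$ be the largest price, and let $C_0=(2d+3)(2d+1)^{5r}$. Choose an integer $t\geq2$ such that
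\begin{equation}\label{eq:lambda}
 \lambda:=t^2-1\geq2\kappa_0(C_0+2),
\end{equation}
and set
\[
 \mu=(d+1)\lambda,\qquad h=1+d+d|A|,\qquad T=\mu+\lambda+ht+2,\qquad b_i=4^iT.
\]

For $i\in[h]$, take disjoint sets $P_i,B_i,B_i'$ of sizes $t,b_i,2b_i$. Let $Z$ be the graph in which, for each $i$, the set $B_i$ is completely joined to $P_i\cup B'_i$ and the set $B_i'$ is a clique. Let $\zeta=e(Z)$. Choose $m$ sufficiently large in terms of all these constants. The \emph{gadget} $\Gamma$ is $K_m$ with the edges of $Z$ deleted. Its \emph{classes} are the sets $P_i,B_i,B_i'$ and the set of the remaining vertices. Fix a vertex $z$ in the last class.

\begin{claim}\label{cl:rigid}
A permutation of $V(\Gamma)$ that preserves every class is an automorphism. Any other permutation sends at least $T$ edges of $\Gamma$ to non-edges.
\end{claim}

\begin{proof}
The first statement is clear. The degrees in $Z$ of the classes are $0$ and the numbers $b_i$, $2b_i+t$, $3b_i-1$. Any two of them differ by at least $2T$. So, if a vertex changes its class, then $\Gamma$ and its image differ in at least $2T$ pairs. The two graphs have equally many edges, and the claim follows.
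\end{proof}

We call $P_1,\ldots,P_h$ the \emph{ports}. One of them is the \emph{anchor}. The others are named $O_s$, for $s\in\cD$, and $I_{s,\alpha}$, for $s\in\cD$ and $\alpha\in A$. A \emph{link} is a complete bipartite graph between two sets of size $t$.

Take a clique $R$ on $2m$ vertices. In it, fix disjoint $t$-sets $Y$ and $Y_s$, $s\in\cD$, and further distinct vertices $y_0,\ldots,y_{\kappa_0}$. The graph $F$ consists of $R$ and the following disjoint \emph{pieces}. The anchor of every gadget in every piece is linked to $Y$.
\begin{enumerate}
\item A single gadget.
\item For each $s\in\cD$ and $\alpha\in A$, two gadgets, with a link from $O_s$ in the first to $I_{s,\alpha}$ in the second.
\item For each cone $\cC$ and each vertex $u$ of $\Gamma$ outside the ports, a piece with one gadget for every vertex of $\cC$. An arc labelled $s$ whose head has colour $\alpha$ is represented by a link from $O_s$ in its tail to $I_{s,\alpha}$ in its head. In the root gadget, $I_{s,\alpha}$ is linked to $Y_s$ for every $s\in\cD$, where $\alpha$ is the colour of the root. The root gadget also has $\kappa(\cC)+1$ \emph{thin} edges, namely $uy_0$ and $zy_1,\ldots,zy_{\kappa(\cC)}$.
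\end{enumerate}
The graph $F$ is connected. The clique $R$ and the gadgets partition $V(F)$, and we call them the \emph{blocks}.

\subsection{Construction of the hypergraph and its properties}

Let $G$ be a weakly $F$-saturated graph on $n\geq2m$ vertices. Suppose that step $i$ of its saturation process adds the edge $e_i$ and completes the copy $F_i$ of $F$. The edges of $G$ are called \emph{original}, and the edges $e_i$ are called \emph{added}.

We maintain a hypergraph on $V(G)$ with pairwise disjoint hyperedges. One of them, $W$, is initially empty. The others are called \emph{live cells}, and initially there are none. Each live cell carries a spanning copy of $\Gamma$, and hence has classes and ports. A vertex that lies in no hyperedge is \emph{fresh}. A block of $F_i$ is \emph{normal} if one of the following holds:
\begin{itemize}
\item it is contained in $W$;
\item it is a gadget and all its vertices are fresh;
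\item it is a gadget, its vertex set is a live cell, and its classes agree with those of the cell.
\end{itemize}
At step $i$ we perform four operations in order.
\begin{enumerate}
\item \emph{Repair.} While some block of $F_i$ is not normal, choose one. Move into $W$, one after another, all the live cells that meet it, and then its fresh vertices.
\item \emph{Creation.} Each gadget of $F_i$ consisting of fresh vertices becomes a live cell.
\item \emph{Recording.} Add $e_i$. Record every link of $F_i$ between two live cells. If a link of $F_i$ joins a port of a live cell to a subset of $W$, declare this port \emph{served}.
\item \emph{Firing.} Move into $W$, one after another, all the live cells that are roots of pieces of the third type. Such a cell \emph{fires} with the cone of its piece.
\end{enumerate}
After the last step the graph is complete. As long as $W\neq V(G)$, we choose a clique of size $2m$ not contained in $W$ and repair it as if it were the block $R$. A \emph{cell} is a set that was a live cell at some time.

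\begin{claim}\label{cl:properties}
At the end of every step, and throughout the repairs, the following holds for every live cell $C$.
\begin{enumerate}
\item[(a)] No added edge meets a fresh vertex.
\item[(b)] An added edge that meets $C$ is of one of two kinds. Either it lies in the copy of $\Gamma$ on $C$ and was added when $C$ was created, or it completed a link from a port of $C$ to a set that was, at that step, a subset of $W$ or a port of another live cell.
\item[(c)] For every vertex $y\notin C$, at least half of the present edges between $y$ and $C$ are original.
\end{enumerate}
\end{claim}

\begin{proof}
After the creation at step $i$, every block of $F_i$ is a live cell or lies in $W$, and the block $R$ lies in $W$. This gives (a). If $e_i$ is thin, then both its ends are in $W$ after the firing. If $e_i$ lies inside a live cell, then it belongs to the copy of $\Gamma$ on that cell by Claim~\ref{cl:rigid}. This copy has all its edges from the step of its creation onwards. All other edges of $F_i$ that meet live cells belong to links, so (b) follows.

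By (b), an added edge from $y$ to $C$ ends in a port, and makes $y$ adjacent to all $t\geq2$ vertices of that port. Hence at most one edge between $y$ and each port is added, which gives (c).
\end{proof}

Let $P$ be a port of a cell $C$, other than the anchor. Let $\ell(P)$ be the number of distinct recorded links between $P$ and the cells moved into $W$ before $C$. Put $\ell^*(P)=\max\{\ell(P),1\}$ if $P$ is served, and $\ell^*(P)=\ell(P)$ otherwise. Define
\[
 \load(C)=\sum_P\ell^*(P).
\]
If $C$ fires, then its ports linked to the sets $Y_s$ are served, and so $\load(C)\geq d$.

\begin{claim}\label{cl:load}
Let $W'$ be the set of vertices moved into $W$ before a cell $C$. At least $\lambda\cdot\load(C)$ original edges join $W'$ to the ports of $C$ other than the anchor.
\end{claim}

\begin{proof}
Fix such a port $P$, and consider the moment when $C$ is moved. Thin edges avoid ports, so Claim~\ref{cl:properties}(b) applies to all added edges at $P$, even if $C$ is firing. It shows that a recorded link contains at most one added edge. Distinct links recorded at $P$ are edge-disjoint. This gives $\lambda\ell(P)$ original edges.

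Now let $P$ be served. If no added edge joins $P$ to $W'$, then the link that served $P$ is original. Otherwise, take the earliest added edge between $P$ and $W'$. It completed a link from $P$ to some set $Y'$. Since cells are moved as a whole, $Y'\subseteq W'$. By the choice of the edge, the other $t^2-1=\lambda$ edges of this link are original.
\end{proof}

\subsection{Semi-invariant}

Define
\[
 \gamma=\frac{e(\Gamma)+\mu}{m},\qquad \Phi=e(G[W])-\gamma|W|.
\]
The \emph{excess} of the firing of a cell $C$ is $\load(C)-d$. The \emph{excess} of the repair of a block is $L+p+1$, where $p$ is the number of cells it moves and $L$ is their total load.

\begin{lemma}\label{lm:increments}
A firing with cone $\cC$ and excess $q$ increases $\Phi$ by at least $\kappa(\cC)+\lambda q$. A repair with excess $q$ increases $\Phi$ by at least $\lambda q/2$.
\end{lemma}

\begin{proof}
The vertices of a cell $C$ were fresh until its creation. So at most one edge was added among the edges of its copy of $\Gamma$ and of the link that joined its anchor to $W$ at that step. These contain at least $e(\Gamma)+\lambda$ original edges, of which at least $e(\Gamma)-1$ lie inside $C$.

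Suppose that $C$ fires at step $i$. By Claim~\ref{cl:properties}(a,b), all its thin edges except possibly $e_i$ are original. Together with Claim~\ref{cl:load}, this shows that $e(G[W])$ grows by at least
\[
 e(\Gamma)+\lambda+\lambda(d+q)+\kappa(\cC)=\gamma m+\lambda q+\kappa(\cC).
\]

Now consider the repair of a block $B$. Let $J$ be the set of its fresh vertices, and let $C_1,\ldots,C_p$ be the live cells that meet it. Split $V(B)$ into its non-empty intersections with $J,W,C_1,\ldots,C_p$, called \emph{parts}. All edges of $B$, except possibly one, are present.

\emph{Suppose that there is only one part.} If it is $J$, then $B$ is a clique on $2m$ fresh vertices. In this case $q=1$, and $\Phi$ grows by at least $\binom{2m}{2}-1-2m\gamma\geq m^2-1-2\mu\geq\lambda/2$. Otherwise, $B$ is a gadget on $C_1$ whose classes disagree with those of $C_1$. By Claims~\ref{cl:rigid} and~\ref{cl:properties}(b), the cell contains at least $T-1$ original edges outside its copy of $\Gamma$. By Claim~\ref{cl:load}, $\Phi$ grows by at least
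\[
 (e(\Gamma)-1)+(T-1)+\lambda L-\gamma m\geq\lambda(L+1)\geq\lambda q/2.
\]

\emph{Suppose that there are at least two parts.} Let $k\geq\max\{p,1\}$ be the number of parts other than $J$. Among the original edges that enter $G[W]$ during the repair, let $\nu$ count those that meet $J$. Let $\nu'$ count those that join some $C_j$ to the old set $W$ or to another $C_{j'}$. Claim~\ref{cl:load} gives $\nu'\geq\lambda L$.

Every present edge that meets $J$ is original. By Claim~\ref{cl:properties}(c), at most $2\nu'$ present edges of $B$ join two different parts other than $J$. Write $\partial X$ for the number of edges of $B$ leaving a part $X$. Then
\[
 \nu+\frac{\nu'}2\geq\frac12\sum_{v\in J}\deg_B(v)+\frac18\sum_{X\neq J}\partial X-1.
\]
Indeed, on the right, an edge that meets $J$ has weight at most $1$, and an edge between two other parts has weight $1/4$. The block $B$ is a clique on at least $m$ vertices with at most $\zeta$ edges deleted. Therefore
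\[
 \nu+\nu'\geq\frac{\lambda L}{2}+\frac{(m-1)|J|}{2}-\zeta+\frac{k(m-1-\zeta)}8-1.
\]
Since $|J|\leq2m$, we have $\gamma|J|\leq(m-1)|J|/2+2\mu$. Each $C_j$ contains at least $\gamma m-\mu-1$ original edges. So $\Phi$ grows by at least
\[
 \frac{\lambda L}2+\frac{k(m-1-\zeta)}8-\zeta-1-2\mu-p(\mu+1).
\]
For large $m$, this is at least $\lambda(L+p+1)/2$.
\end{proof}

Let $Q$ be the total excess of all firings and repairs. Initially $\Phi=0$, and at the end $W=V(G)$. Summing the increments gives the following.

\begin{corollary}\label{co:sum}
If $\cC_v$ denotes the cone with which a cell $v$ fires, then
\[
 e(G)\geq\gamma n+\sum_{v\text{ fires}}\kappa(\cC_v)+\frac{\lambda Q}2.
\]
\end{corollary}

\section{Proof of Theorem~\ref{th:transfer}}\label{sc:transfer}

We prove that
\begin{equation}\label{eq:value}
 w_F=\gamma+\frac{f_{\max}-\val(\cS)}{m},
\end{equation}
which is the theorem with $K=e(\Gamma)+\mu+f_{\max}$.

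\subsection{Upper bound}

We use a standard observation, valid for every graph $F$ with an edge. Let $\delta$ be the least positive degree in $F$.

\begin{claim}\label{cl:absorb}
If a vertex $y$ has at least $\delta-1$ neighbours in a clique on at least $|V(F)|$ other vertices, then all edges from $y$ to this clique can be added.
\end{claim}

\begin{proof}
For each missing edge, let $y$ play a vertex of degree $\delta$ and embed the rest of $F$ in the clique.
\end{proof}

Fix a model $\Omega$ with average score $\bar f$, and a large integer $M$. Take a clique on $3|V(F)|$ vertices, called the \emph{core}, with distinguished sets $Y,Y_s$ and vertices $y_1,\ldots,y_{\kappa_0}$ as in $R$. For every $x\in\Omega$ and $i\in[M]$, add a set $(x,i)$ of $m$ new vertices. If $x$ has colour $\alpha$ and cone $\cC$, then $(x,i)$ receives the following edges:
\begin{itemize}
\item a copy of $\Gamma$ with one edge missing, and a link from its anchor to $Y$;
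\item for each $s\in\cD$, a link with one edge missing from $I_{s,\alpha}$ to the port $O_s$ of $(s^{-1}x,i-1)$, or to $Y_s$ if $i=1$;
\item the edges $zy_1,\ldots,zy_{\kappa(\cC)}$.
\end{itemize}
Finally, join all vertices of the sets $(x,i)$ with $i>M-r$ to the whole core. For fixed $\Omega$, the graph has $mM|\Omega|+O(1)$ vertices and at most
\[
 M|\Omega|\,(\gamma m+f_{\max}-\bar f)+O(1)
\]
edges.

Let us show that it is weakly $F$-saturated. Suppose that we have embedded $R$ and one piece, with $R$ inside a clique that contains the core. Then the remaining pieces fit into unused vertices of the core. So it suffices to exhibit one piece at a time.

First, complete every gadget using the piece of the first type. Next, complete every link using a piece of the second type. For a link to $Y_s$, the first gadget of that piece is placed inside the core.

Now we absorb the sets $(x,i)$ into a clique containing the core, in increasing order of $i$. Let $i\leq M-r$, and let $u$ be a vertex of $(x,i)$ outside the ports. Use the piece of the third type given by $u$ and the cone of $x$, sending the gadget of $(y,j)$ to $(y,i+j)$. The sets linked to the ports $I_{s,\alpha}$ of $(x,i)$ are disjoint and already lie in the clique, so they can play the sets $Y_s$. Any undistinguished vertex of the core can play $y_0$. Thus $u$ can be joined to all these vertices, and Claim~\ref{cl:absorb} absorbs it.

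A vertex in a port of $(x,i)$ has at least $m-ht-b_h\geq m-3b_h$ neighbours in $(x,i)$ outside the ports. The class $B_h'$ shows that $\delta\leq m-3b_h$, so the ports are absorbed too. The sets with $i>M-r$ are absorbed directly by Claim~\ref{cl:absorb}. Letting $M\to\infty$ and taking the supremum over $\Omega$, we get the upper bound in~\eqref{eq:value}.

\subsection{Lower bound}

Let $G$ be as in Section~\ref{sc:pre}, and let $N$ be the number of cells. There are at most $Q$ repairs, and each moves at most $2m$ fresh vertices. Hence
\begin{equation}\label{eq:N}
 N\geq n/m-2Q.
\end{equation}
We turn the set of cells into a model of $\cS$.

Call a cell \emph{regular} if it fires and has load $d$. Give it the colour $\alpha$ of the root of its cone, and colour the other cells arbitrarily. In a regular cell, every port $I_{s,\alpha}$ has $\ell\leq1$. Its remaining ports, apart from the anchor, have $\ell=0$ and are not served. At most $Q$ cells are not regular, and their total load is at most $(d+1)Q$. The total load of all cells is at most $dN+Q$.

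An \emph{$s$-arc} from a cell $u$ to a cell $v$ is a recorded link from the port $O_s$ of $u$ to a port of $v$, where $u$ was moved into $W$ before $v$. At most $\load(v)$ arcs enter $v$. At most one $s$-arc enters a regular cell.

Every regular cell $v$ has an outgoing $s$-arc for each $s\in\cD$. Indeed, when $v$ fires, its port $O_s$ is linked to another block of its piece. This block is a live cell, since $O_s$ is not served, and it is moved later than $v$.

Let $E$ consist of the cells that are not regular, or have two outgoing arcs with the same label, or have an arc to a cell that is not regular. The regular cells of the second kind number at most $(dN+Q)-d(N-Q)=(d+1)Q$. So
\[
 |E|\leq Q+(d+1)Q+(d+1)Q=(2d+3)Q.
\]
For $v\notin E$, let $\tau_sv$ be the head of the unique $s$-arc leaving $v$. This head is regular, so $\tau_s$ is injective. Extend it arbitrarily to a permutation of the set of cells. For a word $w$ over $\cD$, write $\tau_w$ for the corresponding product.

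\begin{claim}\label{cl:cone}
Suppose that $\tau_wv\notin E$ for all words $w$ of length less than $r$, and let $\cC_v$ be the cone of a point $x$. For $i\leq r$ and $w\in\cD^i$, the block that represented $(wx,i)$ when $v$ fired was the live cell $\tau_wv$, and this cell has the colour of $wx$.
\end{claim}

\begin{proof}
We use induction on $i$, the case $i=0$ being trivial. Let $i<r$, let $u=\tau_wv$, and let $s\in\cD$. The port $O_s$ of the regular cell $u$ is not served. So the block of $(swx,i+1)$ was a live cell $u'$, and the link between $u$ and $u'$ was recorded. Since $\ell(O_s)=0$ in $u$, the cell $u'$ was moved after $u$. Thus the link is an $s$-arc, and $u'=\tau_su$. The cell $u'$ is regular, so the port at which this arc enters specifies its colour. By the construction of the piece, this is the colour of $swx$.
\end{proof}

Make the cells into a model by letting $s\in S$ act as $\tau_1^{-1}\tau_s$. Call a cell \emph{tame} if its distance from $E$ exceeds $5r$ in the undirected graph formed by the permutations $\tau_s$. At most $(2d+1)^{5r}|E|\leq C_0Q$ cells are not tame.

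\begin{claim}\label{cl:tame}
In this model, every tame cell $v$ has score $f_{\max}-\kappa(\cC_v)$.
\end{claim}

\begin{proof}
Claim~\ref{cl:cone} applies to every cell $u$ within distance $4r$ of $v$. As $r\geq2$, it shows that $\tau_1u$ has the colour of $u$, and that
\[
 \tau_1\tau_su=\tau_s\tau_1u,\qquad \tau_s\tau_{s^{-1}}u=\tau_1^2u\qquad(s\in\cD).
\]
These identities imply that every $s\in\cD$, including the inverse symbols, acts as $\tau_1^{-1}\tau_s$ on the cells within distance $2r$ of $v$. By induction on the length, they also give $\tau_1^i(wv)=\tau_wv$ for $w\in\cD^i$ and $i\leq r$.

Let $\cC_v$ be the cone of $x$, and let $w,w'\in\cD^r$. Then $wv$ has the colour of $\tau_wv$, which is the colour of $wx$. Moreover, $wv=w'v$ if and only if $\tau_wv=\tau_{w'}v$. Distinct vertices of a cone are represented by distinct blocks, so by Claim~\ref{cl:cone} this happens if and only if $wx=w'x$. Hence $f(v)=f(x)$.
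\end{proof}

The scores in our model sum to at most $\val(\cS)N$, and $0\leq f_{\max}-\val(\cS)\leq\kappa_0$. By Claim~\ref{cl:tame} and~\eqref{eq:N},
\[
 \sum_{v\text{ fires}}\kappa(\cC_v)\geq(f_{\max}-\val(\cS))N-\kappa_0C_0Q\geq(f_{\max}-\val(\cS))\frac nm-\kappa_0(C_0+2)Q.
\]
This holds trivially if $N=0$, again by~\eqref{eq:N}. By~\eqref{eq:lambda}, the term $\lambda Q/2$ in Corollary~\ref{co:sum} covers the loss. This proves the lower bound in~\eqref{eq:value}.\qed

\section{Encoding a c.e.\ set in a scheme}\label{sc:scheme}

\begin{proposition}\label{pr:scheme}
For every c.e.\ set $H$ of positive integers, there are a scheme $\cS$ and a computable sequence of positive integers $k_1,k_2,\ldots$, with $k_{i+1}\geq k_i+2$, such that
\[
 \val(\cS)=\frac\beta4,\qquad\text{where }\ \beta=\sum_{i\in H}2^{-k_i}.
\]
\end{proposition}

\subsection{Tests}

A \emph{test} on $k$ permutations is a Boolean combination of finitely many statements ``$wx=x$'', where each $w$ is a word in these permutations and their inverses. A point $x$ \emph{passes} the test if the combination is true. We use the following theorem. It combines the reduction from tailored games to subgroup tests in~\cite{BCLV} with the theorem $\mathrm{TailoredMIP}^*=\mathrm{RE}$ of~\cite{BCV}.

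\begin{theorem}[Bowen, Chapman, Lubotzky, Vidick~\cite{BCLV}; Bowen, Chapman, Vidick~\cite{BCV}]\label{th:BCLV}
There is an algorithm that, given a Turing machine $\mathcal T$, outputs an integer $k$, a test on $k$ permutations, and a rational $\eta>0$ with the following properties.
\begin{enumerate}
\item If $\mathcal T$ halts, then for some $k$ permutations of some non-empty finite set, all points pass.
\item If $\mathcal T$ does not halt, then for any $k$ permutations of any finite set $\Omega$, at least $\eta|\Omega|$ points fail.
\end{enumerate}
\end{theorem}

In these papers a test is a probability distribution on finitely many Boolean conditions of the above form. The conjunction of the conditions of positive probability gives the stated version. We need to fix the number of permutations, which we do by the usual wreath product construction.

\begin{lemma}\label{lm:three}
There is an algorithm that, given $\mathcal T$, outputs a test $\theta$ on three permutations $a,b,c$ and a positive integer $C$ with the following properties.
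\begin{enumerate}
\item If $\mathcal T$ halts, then for some $a,b,c$ on some non-empty finite set, all points pass $\theta$.
\item If $\mathcal T$ does not halt, then for any $a,b,c$ on any finite set and any subset $U$, at least $|U|/C$ points of $U$ fail $\theta$ or are moved out of $U$ by one of $a,b,c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_0,k,\eta$ be given by Theorem~\ref{th:BCLV}. Put $a_j=b^{-j}ab^j$ for $j\in[k]$, and call $x$ \emph{marked} if $cx=x$. A point $x$ passes $\theta$ if both of the following hold:
\begin{itemize}
\item one of $x,bx,\ldots,b^{k-1}x$ is marked;
\item if $x$ is marked, then all $a_jx$ are marked and $x$ passes $\theta_0$ for $a_1,\ldots,a_k$.
\end{itemize}
This is a test, since $wx$ is marked if and only if $w^{-1}cw$ fixes $x$.

Suppose that all points of $\Omega$ pass $\theta_0$ for permutations $\sigma_j$, indexed by $j\in\mathbb Z_k$. On $\Omega\times\mathbb Z_k\times\mathbb Z_2$, let $a(x,j,\epsilon)=(\sigma_jx,j,\epsilon)$, let $b$ add one to $j$, and let $c$ change $\epsilon$ exactly when $j\neq0$. The marked points are those with $j=0$, and $a_j$ acts on them as $\sigma_j$. So all points pass $\theta$.

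Suppose that $\mathcal T$ does not halt, and let $\xi$ be the number of points counted in the second property. All implied constants below can be computed from $\mathcal T$. A permutation and its inverse move equally many points out of $U$. Hence a word of length $l$ moves at most $l\xi$ points out of $U$.

Let $U_0$ be the set of marked points in $U$. All but $O(\xi)$ points $x\in U$ have $b^jx\in U_0$ for some $0\leq j<k$, so $|U|\leq k|U_0|+O(\xi)$. Each $a_j$ moves $O(\xi)$ points out of $U_0$. Changing it at these points gives a permutation of $U_0$. For each word in $\theta_0$, these changes affect its value at $O(\xi)$ points of $U_0$. So only $O(\xi)$ points of $U_0$ fail $\theta_0$ for the new permutations. Theorem~\ref{th:BCLV} gives $\eta|U_0|=O(\xi)$, and therefore $|U|=O(\xi)$.
\end{proof}

\subsection{Construction of the scheme}

Let $\theta_i$ and $C_i$ be given by Lemma~\ref{lm:three} for a machine that halts if and only if $i\in H$. Write $\theta_i$ in conjunctive normal form. We translate it into a list of \emph{instructions}, beginning with \textsc{start}. The clauses are then treated in turn. For a literal ``$wx=x$'' or ``$wx\neq x$'', append \textsc{reset}, then $\textsc{apply}(v)$ for each letter $v\in\{a,b,c\}^{\pm1}$ of $w$ from right to left, and then \textsc{fixed} or \textsc{moved}, respectively. After the last literal of a clause, append \textsc{check}.

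Fix a Turing machine with a one-sided tape that runs forever, in rounds $i=1,2,\ldots$. It \emph{issues} an instruction by visiting the first tape square in a designated state. At all other times its instruction is \textsc{idle}. In round $i$ it writes down the list for $\theta_i$, issues its entries in order, waits, and issues \textsc{pay}.

Let $l_i$, $j_i$, and $k_i$ be the times at which it issues \textsc{start}, the last entry of the list, and \textsc{pay}. The list is already on the tape at time $l_i$, so we can arrange that $j_i-l_i$ is bounded by a fixed quadratic polynomial in its length. The machine can therefore wait long enough to ensure
\begin{equation}\label{eq:wait}
 2^{k_i-j_i}\geq2^i\cdot17^{2(j_i-l_i)}\,C_i.
\end{equation}

Encode the configuration at time $k$ by a word $u_k$ of length $k+1$ over a fixed finite alphabet, in the usual way. Each letter of $u_{k+1}$ is a fixed function of the letters of $u_k$ in the same position and the two adjacent positions, with a special symbol for positions that do not exist. We call this function the \emph{transition rule}. The first letter of $u_k$ determines the instruction at time $k$.

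Our scheme has eight labels: $\sigma,p_0,p_1,\pi,a,b,c,g$. The colour of a point consists of a letter and four bits. These say whether the point is a \emph{head}, whether it is \emph{flagged}, which \emph{side} (0 or 1) it is on, and what its \emph{clause bit} $\chi$ is. The instruction of a head is the one determined by its letter. A point $x$ is \emph{last} if $\sigma x$ is a head, and it is a \emph{leaf} if it is both a head and last.

A point $x$ is \emph{faulty} if it violates one of the following rules.
\begin{enumerate}
\item[(R1)] If $x$ is a leaf, then its letter is $u_0$, and none of $\pi x,\pi^2x,\pi^3x$ is a leaf.
\item[(R2)] If $x$ is not last, then $p_0x$ and $p_1x$ have the same letter. Moreover, for $j=0,1$, the point $p_jx$ is on side $j$, it is a head if and only if $x$ is, and it is last if and only if $\sigma x$ is. If $\sigma x$ is not last either, then $p_j\sigma x=\sigma p_jx$.
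\item[(R3)] If $x$ is not a leaf, then its letter is obtained by the transition rule from the letters of $p_0\sigma^{-1}x$, $p_0x$, and $p_0\sigma x$. The first position counts as non-existent if $x$ is a head, the second if $x$ is last, and the third if $x$ or $\sigma x$ is last.
\item[(R4)] If $x$ is a flagged head, then so is $vx$ for every $v\in\{a,b,c\}^{\pm1}$, and it has the same instruction as $x$. If this instruction is \textsc{start}, then $\chi(x)=0$.
\item[(R5)] If $x$ is a flagged head with an instruction other than \textsc{start}, then $p_0x$ and $p_1x$ are flagged heads, and $p_0vx=vp_0x$ for every $v\in\{a,b,c\}^{\pm1}$. In addition:
\begin{itemize}
\item $gx=x$ for \textsc{reset}, $p_0gx=vgp_0x$ for $\textsc{apply}(v)$, and $p_0gx=gp_0x$ for the other instructions;
\item $\chi(x)=\chi(p_0x)\vee[gx=x]$ for \textsc{fixed}, and $\chi(x)=\chi(p_0x)\vee[gx\neq x]$ for \textsc{moved};
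\item $\chi(p_0x)=1$ and $\chi(x)=0$ for \textsc{check}, and $\chi(x)=\chi(p_0x)$ for the instructions other than these three.
\end{itemize}
\end{enumerate}
A flagged head with instruction \textsc{pay} is called \emph{paid}. Define
\[
 f(x)=[x\text{ is paid}]-10\,[x\text{ is faulty}].
\]
This is a scheme with $r=4$.

For a head $x$, let $k\geq0$ be least such that $\sigma^kx$ is last. The sequence $x,\sigma x,\ldots,\sigma^kx$ is a \emph{unit} of \emph{level} $k$, and its letters form its \emph{word}. Different units are disjoint. Suppose that a unit of level $k\geq1$ has no faulty point. By (R2) and (R3), the heads $p_0x$ and $p_1x$ start two units of level $k-1$, its \emph{children}. They have the same word, and the transition rule turns it into the word of their parent. The side bits ensure that the two children are distinct and that a unit is a child of at most one unit without faulty points.

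\subsection{Upper bound}

Consider any model $\Omega$, and let $\phi$ be the number of faulty points. We show that at most $\beta|\Omega|/4+10\phi$ points are paid.

Call a unit of level $k$ \emph{bad} if it has a faulty point or its word is not $u_k$. A bad unit without faulty points has positive level and two bad children. So at most half of the bad units are of this kind, and there are at most $2\phi$ bad units in total. Let $N_k$, $N_k^{\rm bad}$, and $N_k^{\rm fl}$ count the units of level $k$, the bad ones, and those with a flagged head.

By (R1), the sets $\{x,\pi x,\pi^2x,\pi^3x\}$ for non-faulty leaves $x$ have size four and are disjoint. Thus $N_0\leq|\Omega|/4+\phi$. Counting children gives $N_k\leq N_{k-1}/2+N_k^{\rm bad}$. Since $\beta\leq1$, we obtain
\begin{equation}\label{eq:true}
 \sum_{i\in H}N_{k_i}\leq\beta N_0+2\sum_kN_k^{\rm bad}\leq\frac{\beta|\Omega|}4+5\phi.
\end{equation}

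\begin{claim}\label{cl:false}
If $i\notin H$, then $N_{k_i}^{\rm fl}\leq2^{-i}\phi+\sum_{k=l_i}^{k_i}N_k^{\rm bad}$.
\end{claim}

\begin{proof}
Put $J=j_i-l_i$. For a point $x$ and $0\leq j\leq J$, write $x_j=p_0^{J-j}x$. Let $U$ be the set of points $x$ such that each $x_j$ is a flagged head with the instruction issued at time $l_i+j$.

Suppose that $x\in U$ has no faulty point within distance $2J$ in the graph formed by the eight permutations. Let $w$ be a word of length at most $J$ in $a,b,c$ and their inverses. By (R4) and (R5), each $wx_j$ is a flagged head with the instruction of $x_j$, and $p_0wx_j=wx_{j-1}$ for $j\geq1$. It follows that $wx_j=x_j$ if and only if $wx=x$. The same argument for a single letter shows that $ax,bx,cx\in U$.

Once a \textsc{reset} has occurred, let $w_j$ be the product of the letters applied since the latest one, up to time $l_i+j$. We have $gx_j=w_jx_j$ by induction on $j$. For example, at an instruction $\textsc{apply}(v)$,
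\[
 p_0gx_j=vgx_{j-1}=vw_{j-1}x_{j-1}=p_0vw_{j-1}x_j,
\]
and $p_0$ is injective. Hence $\chi(x_j)$ records whether a true literal has occurred so far in the current clause of $\theta_i$, evaluated at $x$. Every \textsc{check} succeeds, so $x$ passes $\theta_i$.

At most $17^{2J}\phi$ points lie within distance $2J$ of a faulty point. Lemma~\ref{lm:three} now gives $|U|\leq C_i17^{2J}\phi$.

Take a flagged head $x$ of level $j_i$ that is not in $U$. Following the children $p_0x,p_0^2x,\ldots$ from its unit, we meet a bad unit at a level between $l_i$ and $j_i$. The first such unit determines $x$. Hence
\[
 N_{j_i}^{\rm fl}\leq|U|+\sum_{k=l_i}^{j_i}N_k^{\rm bad}.
\]
For $j_i<k\leq k_i$, rule (R5) gives $N_k^{\rm fl}\leq N_{k-1}^{\rm fl}/2+N_k^{\rm bad}$. Iterating this and using~\eqref{eq:wait} completes the proof.
\end{proof}

At most $2\phi$ paid heads lie in bad units. Every other paid head has level $k_i$ for some $i$. The intervals $[l_i,k_i]$ are disjoint, so by Claim~\ref{cl:false} the indices $i\notin H$ contribute at most $3\phi$. Adding~\eqref{eq:true}, we get at most $\beta|\Omega|/4+10\phi$ paid points. Thus $\val(\cS)\leq\beta/4$.

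\subsection{Lower bound}

Let $H'\subseteq H$ be finite, and let $L$ exceed $k_i$ for all $i\in H'$. For $i\in H'$, choose a set $\Omega_i$ on which all points pass $\theta_i$. Put $\Omega^*=\prod_{i\in H'}\Omega_i$. Take a complete binary tree of height $L$. For each $\omega\in\Omega^*$ and each node of height $k$, create a unit with word $u_k$, permuted cyclically by $\sigma$.

Let $p_j$ send each point that is not last to the point in the same position of the $j$th child, keeping $\omega$. Extend $p_j$ arbitrarily to a permutation, and set the side bits accordingly.

Flag the heads whose levels lie in $[l_i,k_i]$ for some $i\in H'$. On these heads, let $a,b,c$ act on the $i$th coordinate of $\omega$. Let $g$ act on that coordinate as the product of the letters applied since the latest \textsc{reset} of the round, or trivially before the first one. On all other points these four permutations act trivially. Define the clause bits by the recursion in (R4) and (R5). Every \textsc{check} succeeds by the choice of $\Omega_i$, so (R2)--(R5) hold everywhere.

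There are $n_0=2^L|\Omega^*|$ leaves, and the total number of points is
\[
 n_0\sum_{k=0}^L(k+1)2^{-k}=n_0\left(4-(L+3)2^{-L}\right).
\]
Form as many disjoint $4$-cycles of $\pi$ as possible, each with one leaf and three other points, and let $\pi$ fix the rest. As $L\to\infty$, only $o(n_0)$ points violate (R1). Exactly $n_0\sum_{i\in H'}2^{-k_i}$ points are paid. Hence $\val(\cS)\geq\frac14\sum_{i\in H'}2^{-k_i}$ for every finite $H'\subseteq H$. This proves Proposition~\ref{pr:scheme}.\qed

\section{Proofs of Theorems~\ref{th:degrees} and~\ref{th:rate}}\label{sc:main}

We begin with Alon's subadditivity argument~\cite{Alon}. Let $F$ be any graph with an edge, let $v=|V(F)|$, and for $n\geq v$ put
\[
 w(n)=\min_{v\leq n'\leq n}\frac{\wsat(n',F)+v^2}{n'}.
\]

\begin{claim}\label{cl:above}
The sequence $w(n)$ is computable, non-increasing, and converges to $w_F$.
\end{claim}

\begin{proof}
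It suffices to show that $w_F\leq(\wsat(n,F)+v^2)/n$ for $n\geq v$. Take $k$ disjoint extremal graphs on $n$ vertices. Join $v$ vertices of each of the last $k-1$ graphs to $v$ vertices of the first. Each graph can be completed to a clique. Claim~\ref{cl:absorb} then absorbs into the first clique the $v$ chosen vertices of every other one, and afterwards the rest. So $\wsat(kn,F)\leq k(\wsat(n,F)+v^2)$, and we let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:degrees}]
By Claim~\ref{cl:above}, the set of rationals greater than $w_F$ is c.e. This set is Turing equivalent to $w_F$, which proves the converse statement.

Given $H$, Proposition~\ref{pr:scheme} and Theorem~\ref{th:transfer} provide a connected graph $F$ with
\[
 w_F=\frac{K-\beta/4}{m},\qquad\beta=\sum_{i\in H}2^{-k_i}.
\]
Clearly $H$ computes $w_F$. For the other direction, define a \emph{decoder}. Given $i$ and a rational $y$, it finds a set $I\subseteq[i]$ for which $\sum_{j\in I}2^{-k_j}$ is closest to $4(K-my)$, and answers whether $i\in I$. These sums differ from one another by at least $2^{-k_i}$, while $\sum_{j>i}2^{-k_j}\leq2^{-k_i}/3$. So the decoder correctly decides whether $i\in H$ whenever
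\[
 |y-w_F|\leq\rho_i:=\frac{2^{-k_i}}{32m}.
\]
Hence $w_F$ computes $H$. If $H$ is undecidable, then $w_F$ is not computable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rate}]
Let $\varphi_e$ be the $e$th partial computable function, and let $\langle e,j\rangle$ be a computable pairing with positive values. Take the graph $F$ from the previous proof for
\[
 H=\{\langle e,j\rangle:\varphi_e(j)=1\}.
\]
Given $\varepsilon(n)$, put $\varepsilon'(n)=\varepsilon(n)+v^2/n$. For any index $e$, we can compute integers $v\leq n_0<n_1<\cdots$ with $\varepsilon'(n_j)<\rho_{\langle e,j\rangle}$ for all $j$. By Kleene's recursion theorem, there is an index $e$ such that $\varphi_e(j)=1$ if the decoder answers ``no'' on the input $(\langle e,j\rangle,w(n_{j+1}))$, and $\varphi_e(j)=0$ otherwise.

The decoder is wrong on each of these inputs. Therefore $w(n_{j+1})-w_F>\rho_{\langle e,j\rangle}$. For $n_j\leq n\leq n_{j+1}$, it follows that
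\[
 \frac{\wsat(n,F)+v^2}{n}\geq w(n_{j+1})>w_F+\varepsilon'(n_j)\geq w_F+\varepsilon(n)+\frac{v^2}{n}.
\]
This gives the required inequality for all $n\geq n_0$.
\end{proof}

\section{Discussions and remaining questions}\label{sc:further}

Theorem~\ref{th:degrees} determines the Turing degrees of weak saturation limits, but not the set of limits itself. By Claim~\ref{cl:above}, every $w_F$ is the limit of a computable non-increasing sequence of rationals. Below $3/2$, the possible values are described in~\cite{AH}. We expect that there are no further restrictions.

\begin{conjecture}
A real number $w\geq3/2$ is a weak saturation limit if and only if it is the limit of a computable non-increasing sequence of rationals.
\end{conjecture}

Our proof falls short of this in two ways. The test for the index $i$ receives only the very small weight $2^{-k_i}$, which restricts the numbers we obtain. Also, our gadgets are dense, so $w_F$ is large.

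The results of~\cite{AH} show that $w_F$ is rational when $F$ has minimum degree at most $2$. Is there a graph of minimum degree $3$ with an uncomputable limit? It would also be interesting to prove Theorem~\ref{th:degrees} without Theorem~\ref{th:BCLV}.

\end{document}
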